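\documentclass[12pt,reqno]{amsart}

\usepackage{times}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Free Fisher information and Cartan subalgebras]{Absence of Cartan subalgebras under finite non-tracial free Fisher information}
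\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a non-abelian von Neumann algebra with a faithful normal state. We prove that if some modular invariant generating space of $M$ has a non-zero conjugate variable, then $M$ is a prime factor without Cartan subalgebras. This covers finite free Fisher information in the non-tracial senses of Shlyakhtenko and of Nelson, with no condition on the modular spectrum and no regularity of the conjugate variable beyond square integrability. Moreover, $M$ has no diffuse amenable regular subalgebra with expectation, and no tensor product $M\vt P$ has a Cartan subalgebra. The proofs rest on a uniqueness theorem for averages of dual operators over amenable subalgebras of the continuous core.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a von Neumann algebra. A subalgebra $Q\subseteq M$ is {\it with expectation} if it is the range of a faithful normal conditional expectation, and it is {\it regular} if its normalizer $\Nor_M(Q)=\{v\in \U(M):vQv^*=Q\}$ generates $M$. A {\it Cartan subalgebra} is a maximal abelian subalgebra with both properties. In \cite{Vo96}, Voiculescu showed that a tracial von Neumann algebra has no Cartan subalgebra if it is generated by $n\geq 2$ self-adjoint elements of finite microstates free entropy, and Ge \cite{Ge98} showed that such an algebra is prime.

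\vspace{4pt}

The microstates-free theory of \cite{Vo98} is built on {\it conjugate variables}. These are vectors $\xi_i\in L^2(M,\tau)$ satisfying the integration by parts formula
\begin{equation}\label{eq-tracial}
\la y,\xi_i\ra=(\tau\otimes\tau)(\partial_i y),\qquad y\in\C\la X_1,\dots,X_n\ra,
\end{equation}
where $\partial_i$ is the $i$-th free difference quotient. The tuple has {\it finite free Fisher information} if all $\xi_i$ exist. For $n\geq2$ it then generates a factor without property Gamma \cite{Da10}. Dabrowski and Ioana \cite{DI16} took up the problem of carrying the theorems of Voiculescu and Ge over to this setting. They obtained primeness for $n\geq 3$, and they excluded Cartan subalgebras under the additional {\it Lipschitz condition}
\begin{equation}\label{eq-lip}
\overline{\partial_j}\,\xi_i\in M\vt M^{\rm op},\qquad 1\leq i,j\leq n,
\end{equation}
which serves to construct a deformation of $M$ inside $M*L(\mathbb{F}_\infty)$.

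\vspace{4pt}

Conjugate variables make sense for states that are not traces. Free Fisher information was defined for arbitrary faithful normal states by Shlyakhtenko \cite{Sh03}, and for eigenoperators of the modular group by Nelson \cite{Ne17}. In the latter setting Nelson proved factoriality, determined the type, and proved fullness in type ${\rm III}_\lambda$, $0<\lambda<1$. Absence of Cartan subalgebras in type III has been established family by family, for instance for free Araki--Woods factors \cite{Sh00,HR11}, for free products \cite{BHR14} and, as a consequence of strong solidity, for $q$-Araki--Woods factors \cite{Is26}. See also \cite{KW26} for solidity results obtained from derivations in type III. The theorems of \cite{HR11,BHR14,Is26} descend from \cite{OP10}. They use a free product decomposition, or a deformation together with an approximation property, and none of these is supplied by the existence of a conjugate variable.

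\vspace{4pt}

In this paper we show that finite non-tracial free Fisher information alone excludes Cartan subalgebras, and that a single conjugate variable is enough. Let $\varphi$ be a faithful normal state on $M$ with cyclic vector $\Omega$, and let $\X$ be a self-adjoint subspace which generates $M$ and is globally invariant under the modular group. We call $\xi\in L^2(M,\varphi)\ominus\C\Omega$ a conjugate variable for $\X$ if
\begin{equation}\label{eq-conj}
\la x_1\cdots x_n\Omega,\xi\ra=\sum_{j=1}^n\varphi(x_1\cdots x_{j-1})\,\la x_j\Omega,\xi\ra\,\varphi(x_{j+1}\cdots x_n)
\end{equation}
for all $x_1,\dots,x_n\in\X$. All von Neumann algebras below have separable predual. Assuming only that $M$ is not abelian and that \eqref{eq-conj} has a non-zero solution, we prove the following.
\begin{enumerate}
\item For every von Neumann algebra $P$, the tensor product $M\vt P$ has no Cartan subalgebra. In particular $M$ has none (Theorem \ref{thm-cartan}).
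\item $M$ has no diffuse amenable regular subalgebra with expectation (Theorem \ref{thm-regular}).
\item $M$ is a prime factor (Theorem \ref{thm-prime}).
\end{enumerate}
A single semicircular element shows that abelian algebras must be left out. The modular operator may have any spectral type, and $\X$ may be infinite dimensional. When $\varphi$ is a trace, the statements apply to \eqref{eq-tracial} without the condition \eqref{eq-lip}. We do not treat the weaker hypothesis of finite microstates-free entropy.

\vspace{4pt}

The main step is taken in Section \ref{sec:average}, inside a semifinite algebra $N$ that will later be the continuous core. We consider {\it dual operators} $T$ on $L^2(N)$, which are relative versions of the dual systems of \cite{Vo98}, and we average them over the right action $R_g$ of the unitary group of an amenable subalgebra $Q$:
\begin{equation}\label{eq-intro-average}
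\Phi_m(T)=\int_{\U(Q)}R_g^*\,T\,R_g\,dm(g).
\end{equation}
In general such an average depends on the invariant mean $m$. Under a diffuseness assumption on $Q$, Theorem \ref{thm-unique} shows that all means which are also {\it invariant under inversion} give the same result. Hence \eqref{eq-intro-average} commutes with the whole normalizer of $Q$. The uniqueness comes from an identity that expresses products of two dual operators linearly in each of them (Lemma \ref{lem-cotlar}). It is a relative of the Cotlar identity of Mei and Ricard for free Hilbert transforms \cite{MR17}. The relevance of such transforms to the structure of free group factors was pointed out by Ozawa \cite{Oz10}.

\vspace{4pt}

In Section \ref{sec:dual} we construct bounded dual operators from a conjugate variable that is only square integrable. We then find a combination of them whose average cannot commute with the right action of all of $N$. The three statements above are deduced in Section \ref{sec:app}.

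\section{Preliminaries}\label{sec:pre}

Inner products are linear in the first variable. We refer to \cite{Ta03} for modular theory and crossed products.

\subsection{Conjugate variables}

Let $\varphi$ be a faithful normal state on $M$ and $H=L^2(M,\varphi)$. We write $\Delta$, $J$, $\sigma$ and $M_\varphi$ for the modular operator, conjugation, group and centralizer, and $p_\Omega$ for the projection onto $\C\Omega$. If $a\in M$ is entire for $\sigma$, then $\rho(a)=J\sigma_{i/2}(a)^*J\in M'$ satisfies
\begin{equation}\label{eq-rho}
\rho(a)y\Omega=ya\Omega\quad(y\in M),\qquad \rho(a)^*=\rho(a^\flat),\quad\text{where } a^\flat=\sigma_{-i}(a^*).
\end{equation}

A {\it generating space} is a self-adjoint, globally $\sigma$-invariant linear subspace $\X\subseteq M$ that generates $M$. The unital algebra it generates is denoted by $\Pol(\X)$. A {\it conjugate variable} for $\X$ is a vector $\xi\perp\Omega$ satisfying \eqref{eq-conj}, and we put $f_\xi(x)=\la x\Omega,\xi\ra$. If $\xi\neq0$, then $f_\xi$ does not vanish on $\X$. The conjugate variables form a closed subspace of $H$ which is invariant under $\Delta^{it}$. Taking adjoints in \eqref{eq-conj} shows that, for a conjugate variable $\xi$ in the domain of $\Delta^{-1/2}$, the vector $\xi'=J\Delta^{-1/2}\xi$ is again a conjugate variable, with
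\begin{equation}\label{eq-adjoint}
f_{\xi'}(x)=\overline{f_\xi(x^*)}.
\end{equation}

Both sides of \eqref{eq-conj} are $\sigma$-weakly continuous in each $x_j$. So the conjugate variables do not change if we replace $\X$ by the set of all entire elements of its $\sigma$-weak closure, and in the proofs we always do so. Then $\X^\flat=\X$, and $\rho(\X)$ is a self-adjoint set generating $M'$.

\begin{example}\label{ex-conj}
A non-zero conjugate variable exists in each of the following situations, where $M$ is the algebra generated by $\X$.
\begin{enumerate}
\item The state is a trace and $\Phi^*(X:B)<\infty$ in the sense of \cite{Vo98}. Take $\X=\C X+B$. This includes \eqref{eq-tracial}.
\item The subalgebra $B$ is globally $\sigma$-invariant, $X=X^*\neq0$, and $\Phi^*_\varphi(X:B)<\infty$ in the sense of \cite{Sh03}. Take $\X=B+{\rm span}\{\sigma_t(X):t\in\R\}$ and $\xi=J_\varphi(X:B)$. This includes tuples with $\Phi_\varphi^*(X_1,\dots,X_n)<\infty$.
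\item The space $\X$ is spanned by a finite self-adjoint set of eigenoperators of $\sigma$ with finite free Fisher information in the sense of \cite{Ne17}.
\item Let $(M_0,\varphi_0)$ be arbitrary, let $B\subseteq M_0$ be a subalgebra globally invariant under the modular group, and let $y=y^*\in M_0$. Let $s\neq0$ be one of the semicircular generators of a free Araki--Woods algebra $(\Gamma,\chi)$ \cite{Sh97}. Inside $(M_0,\varphi_0)*(\Gamma,\chi)$ put $\X=B+{\rm span}\{\sigma_t(y+s):t\in\R\}$. The only non-vanishing free cumulants of $s$ with elements of $\X$ have order two. So the projection $\xi$ of $s\Omega$ onto $L^2(M)$ satisfies \eqref{eq-conj}, and $f_\xi(y+s)=\chi(s^2)\neq0$.
\end{enumerate}
\end{example}

\subsection{Continuous cores and intertwining}\label{sec:core}

Let $P$ be a von Neumann algebra with a faithful normal state $\omega$. We put
\[
\M=M\vt P,\qquad N=\M\rtimes_{\sigma^{\varphi\otimes\omega}}\R,\qquad D=P\rtimes_{\sigma^\omega}\R\subseteq N,
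\]
and denote by $\lambda_t\in D$ the canonical unitaries. The canonical trace $\Tr$ of $N$ is semifinite on $D$. The trace preserving expectation $E:N\to D$ satisfies $E(xd)=\varphi(x)d$ for $x\in M$ and $d\in D$. We identify
\[
L^2(N)=H\otimes L^2(D),\qquad xd\longleftrightarrow x\Omega\otimes d .
\]
Left multiplication by $x\in M$, $p\in P$ and $\lambda_t$ becomes $x\otimes1$, $1\otimes p$ and $\Delta^{it}\otimes\lambda_t$ respectively. The dual action has fixed point algebra $\M$ and is implemented by unitaries acting on the second tensor factor only. Therefore
\begin{equation}\label{eq-fixed}
S\in B(H),\quad S\otimes1\in N\quad\Longrightarrow\quad S\in M .
\end{equation}

For a faithful normal state $\psi$ on $\M$, let $L_\psi\subseteq N$ be generated by the unitaries $[D\psi:D(\varphi\otimes\omega)]_t\lambda_t$. Then $\Tr$ is semifinite on $L_\psi$, the algebra $L_\psi$ commutes with $\M_\psi$, and $N$ is generated by $\M$ and $L_\psi$. Every finite subalgebra of $\M$ with expectation lies in some $\M_\psi$.

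We use Popa's intertwining relation \cite{Po06} in the form given in \cite{HI17} for subalgebras of $\M$ with expectation. Three facts are needed.
\begin{enumerate}
\item[(I1)] If $Q_1\preceq Q_2$, then there is a unital normal $*$-homomorphism from a non-zero corner of $Q_1$ into a non-zero corner of $Q_2$. This is part of the definition.
\item[(I2)] If $Q$ is finite and $Q\npreceq P$, then there is a net $u_k\in\U(Q)$ such that $(\varphi\otimes{\rm id})(au_kb)\to0$ strongly for all $a,b\in\M$ \cite[Theorem 4.3]{HI17}.
\item[(I3)] If $Q_1\preceq Q_2$, then $Q_2'\cap\M\preceq Q_1'\cap\M$ \cite[Lemma 4.9]{HI17}.
\end{enumerate}
We also recall that a diffuse von Neumann algebra has a faithful normal state with diffuse centralizer, and hence a diffuse abelian subalgebra with expectation \cite[Lemma 2.1]{HU16}.

\subsection{Means and admissible subalgebras}\label{sec:means}

Let $N$ be any von Neumann algebra with a faithful normal semifinite trace $\Tr$, and let $D\subseteq N$ be a subalgebra with a trace preserving expectation $E$. We put $\fn=N\cap L^2(N)$ and write $R_az=za$ for $a\in N$ and $z\in L^2(N)$.

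We consider von Neumann subalgebras $Q\subseteq qNq$, with unit a projection $q\in N$, such that
\begin{equation}\label{eq-F}
\Tr\text{ is semifinite on }Q'\cap qNq .
\end{equation}
Then $q$ is an increasing limit of projections of finite trace in $Q'\cap qNq$, so $Q$ is finite. The $Q$-central vectors of $qL^2(N)q$ form the space $L^2(Q'\cap qNq)$. We denote by $\Pi$ the projection of $L^2(N)$ onto this space.

A {\it mean for $Q$} is a state $m$ on $\ell^\infty(\U(Q))$ that is invariant under $g\mapsto g^*$, and under left and right translations by the elements of some subgroup $\mathcal G\subseteq\U(Q)$ generating $Q$. We write $m(F(g))$ for the value of $m$ on a function $F$, and take means of vectors and operators in the weak sense. If $Q$ is amenable, it is generated by an increasing sequence of finite dimensional subalgebras \cite{Co76}. The signed permutation matrices for compatible systems of matrix units form a locally finite generating group, so a mean for $Q$ exists.

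If $\zeta$ is a vector in a normal $Q$-bimodule, then $m(g\zeta g^*)$ commutes with $\mathcal G$, hence with $Q$. It also has the same inner product as $\zeta$ with each central vector. Thus
\begin{equation}\label{eq-ergodic}
m(g\zeta g^*)\text{ is the projection of $\zeta$ onto the $Q$-central vectors,}
\end{equation}
whichever mean is used.

We call $Q$ {\it admissible} if it is amenable, satisfies \eqref{eq-F}, and contains a net of unitaries $u_k$ with
\begin{equation}\label{eq-null}
\norm{E(xu_ky)}_2\to0,\qquad x,y\in\fn.
\end{equation}
Admissibility passes to $vQv^*$ for $v\in\U(N)$, and to $Qp$ for non-zero projections $p\in Q'\cap qNq$. The second part of the next lemma is the usual passage to the core, as in \cite{HR11}.

\begin{lemma}\label{lem-adm}
\begin{enumerate}
\item If $Q$ is admissible and $m$ is a mean for $Q$, then $m(\norm{E(xgy)}_2)=0$ for all $x\in\fn$ and $y\in N$.
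\item In the setting of Section \ref{sec:core}, let $Q\subseteq\M$ be finite, amenable and with expectation. If $Q\npreceq P$, or if $Q$ is a diffuse subalgebra of $M$, then $Q$ is admissible in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the $N$-bimodule $L^2(\la N,e_D\ra)$ of the basic construction, the vectors $xe_Dy$ with $x,y\in\fn$ are total, and
\[
\la gy_1e_Dy_2g^*,x_1e_Dx_2\ra=\Tr\big(E(x_1^*gy_1)E(y_2g^*x_2^*)\big).
\]
By \eqref{eq-null} these coefficients tend to $0$ along $g=u_k$. So no non-zero vector $\zeta$ satisfies $g\zeta g^*=\zeta$ for all $g\in\U(Q)$. For $x,y\in\fn$, \eqref{eq-ergodic} now gives
\[
m(\norm{E(xgy)}_2^2)=m(\la gye_Dy^*g^*,x^*e_Dx\ra)=0.
\]
For general $y\in N$, approximate $xq$ in $\norm{\cdot}_2$ by $xp$ with $p\in Q'\cap qNq$ a projection of finite trace, and use $xpgy=xg(py)$.

(2) Condition \eqref{eq-F} holds because $Q$ commutes with some $L_\psi$. In both cases there are $u_k\in\U(Q)$ with $(\varphi\otimes{\rm id})(au_kb)\to0$ strongly for all $a,b\in M$. This is (I2) in the first case, and in the second any weakly null sequence will do. Hence \eqref{eq-null} holds for $x=d'a$ and $y=bd$ with $d,d'\in D\cap\fn$. Elements of either form are total in $L^2(N)$, and
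\[
\norm{E(xu_ky)}_2\leq\min\{\norm{x}\norm{y}_2,\norm{x}_2\norm{y}\}.
\]
Approximating first $y$ and then $x$ gives \eqref{eq-null}.
\end{proof}

\section{Canonical averages of dual operators}\label{sec:average}

In this section $D\subseteq N$ is as in Section \ref{sec:means}, and $\X\subseteq N$ is a self-adjoint set such that $D\cup\X$ generates $N$. A {\it dual operator} is an operator $T\in B(L^2(N))$ such that
\begin{equation}\label{eq-dual}
[T,R_d]=0\quad(d\in D),\qquad [T,R_a]L^2(N)\subseteq L^2(D)\quad(a\in\X).
\end{equation}
For $u\in\fn$ we write $T^*(u)\in L^2(N)$ for the image of the vector $u$. Products such as $T^*uT$ are compositions, in which $u$ acts by left multiplication.

\begin{lemma}\label{lem-cotlar}
Let $T_1,T_2$ be dual operators and let $u\in\fn$. Put $A=T_2^*(u)$ and $B=T_1^*(u^*)$. Then the sesquilinear form
\[
\Gamma(z,w)=\la uT_1z,T_2w\ra-\la T_1z,A^*w\ra-\la B^*z,T_2w\ra,\qquad z,w\in\fn,
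\]
satisfies $\Gamma(za,w)=\Gamma(z,wa^*)$ for all $a\in N$.
\end{lemma}

\begin{proof}
The elements $a$ for which the identity holds for all $z,w$ form a $\sigma$-weakly closed subalgebra containing $D$. So it suffices to take $a\in\X$. The vectors
\[
\alpha=T_1(za)-(T_1z)a,\qquad\beta=T_2(wa^*)-(T_2w)a^*
\]
belong to $L^2(D)$, and expanding both sides gives
\begin{multline*}
\Gamma(za,w)-\Gamma(z,wa^*)\\
=\big(\la u\alpha,T_2w\ra-\la\alpha,A^*w\ra\big)-\big(\la uT_1z,\beta\ra-\la B^*z,\beta\ra\big).
\end{multline*}
For $d\in D\cap\fn$ we have $T_2^*(ud)=Ad$ and $T_1^*(u^*d)=Bd$. Hence
\[
\la ud,T_2w\ra=\la d,A^*w\ra,\qquad \la uT_1z,d\ra=\la B^*z,d\ra.
\]
These equalities extend to $d\in L^2(D)$ by continuity, so both brackets vanish.
\end{proof}

Let $m$ be a mean for $Q\subseteq qNq$. We define $\Phi_m$ on $B(L^2(N))$ by
\[
\la\Phi_m(X)z,w\ra=m(\la X(zg),wg\ra).
\]
This map is completely positive and bimodular over the left action of $N$. Its values satisfy $\Phi_m(X)=R_q\Phi_m(X)R_q$, and they commute with $R(Q)$ by left invariance of $m$. For $z,w\in\fn q$, Lemma \ref{lem-cotlar} gives $\Gamma(zg,wg)=\Gamma(z,w)$. Taking the mean, we obtain
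\begin{equation}\label{eq-affine}
\la\Phi_m(T_2^*uT_1)z,w\ra=\Gamma(z,w)+\la\Phi_m(T_1)z,A^*w\ra+\la B^*z,\Phi_m(T_2)w\ra .
\end{equation}
The point of this formula is that $\Gamma$, $A$ and $B$ do not depend on $m$.

We say that a dual operator $T$ is {\it $m$-null} if
\begin{equation}\label{eq-mnull}
m\big(\norm{[T^*,R_a](xgy)}_2\big)=0,\qquad a\in\X,\ x\in\fn,\ y\in N.
\end{equation}
By \eqref{eq-dual}, the operator $[T^*,R_a]=-[T,R_{a^*}]^*$ vanishes on $L^2(D)^\perp$. So Lemma \ref{lem-adm}(1) shows that {\it if $Q$ is admissible, then every dual operator is $m$-null}.

\begin{lemma}\label{lem-commute}
Let $Q$ satisfy \eqref{eq-F}, let $m$ be a mean for $Q$, and let $T$ be an $m$-null dual operator. Let $a,b\in N$ and $z,\eta\in L^2(N)$. Then
\[
m\big(|\la T^*(zga)-T^*(zg)a,\,w_g\ra|\big)=0
\]
both for $w_g=bg\eta$ and for $w_g=\eta gb$.
\end{lemma}

\begin{proof}
The mean is at most $2\norm{T}\norm{a}\norm{zq}_2\sup_g\norm{w_g}_2$. So we may assume that $z=xp$, where $x\in\fn$ and $p\in Q'\cap qNq$ is a projection of finite trace. In the second case we may likewise assume $\eta=x'p$ with $x'\in\fn$. Then $w_g=x'g(pb)$, so only the first case has to be treated.

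If $a=a_1\cdots a_n$ with $a_j\in D\cup\X$, then
\[
[T^*,R_a](zg)=\sum_{j=1}^n\big([T^*,R_{a_j}](zga_1\cdots a_{j-1})\big)a_{j+1}\cdots a_n,
\]
and the claim follows from \eqref{eq-mnull}. For general $a$, let $a_0$ be a linear combination of such products. Since $zg=xgp$, replacing $a$ by $a_0$ changes the inner product by at most
\[
\norm{T}\norm{b}\big(\norm{x}\norm{\eta}_2\norm{p(a-a_0)}_2+\norm{z}_2\norm{\eta(a-a_0)^*}_2\big).
\]
This bound does not depend on $g$. It can be made arbitrarily small, because the elements $a_0$ are $*$-strongly dense in $N$.
\end{proof}

In the situation of Lemma \ref{lem-commute}, let $v\in N$ satisfy $qvv^*=q$ and let $z,w\in L^2(N)$. Under the mean we may replace $\la zgv,T^*(wgv)\ra$ by $\la zgv,T^*(wg)v\ra=\la zg,T^*(wg)\ra$. This gives
\begin{equation}\label{eq-drop}
m(\la T(zgv),wgv\ra)=\la\Phi_m(T)z,w\ra.
\end{equation}

The next proposition is the heart of the argument. It confines all $Q$-equivariant averages to a ball centered at $\Phi_m$, in the manner of Weyl's limit circle for Sturm--Liouville operators.

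\begin{proposition}\label{prop-ball}
Let $Q\subseteq qNq$ satisfy \eqref{eq-F}, let $m$ be a mean for $Q$, and let $T_1,\dots,T_r$ be $m$-null dual operators. Fix $x_1,\dots,x_r\in\fn$ and $y\in\fn q$, and put $S=\sum_ix_iT_i$. Let $\Phi=\Phi_n$, where $n$ is a mean for some subalgebra with the same unit $q$, and suppose that every $\Phi(T_i)$ commutes with $R(Q)$. Then the number
\[
V(\Phi)=m\big(\la\Phi(S^*gS)(yg^*),y\ra\big)
\]
has the following properties.
\begin{enumerate}
\item It is the same for all means $m$ for $Q$, and $V(\Phi)\geq\norm{\Pi\Phi(S)y}_2^2$.
\item There is a constant $C(m)$, independent of $\Phi$, such that
\begin{equation}\label{eq-ball}
V(\Phi)=C(m)+2\re\la\Pi\Phi(S)y,\Pi\Phi_m(S)y\ra.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $h\in Q$ put $\Theta(h)=\Phi(S^*hS)=\sum_{i,j}\Phi(T_j^*x_j^*hx_iT_i)$. This is a completely positive map. Apply \eqref{eq-affine} for the mean $n$ to the pairs $(T_i,T_j)$, with $u=x_j^*hx_i$. The right hand side is $\sigma$-weakly continuous in $h$ on bounded sets, so $\Theta$ is normal. By Lemma \ref{lem-cotlar} and the hypothesis on $\Phi(T_i)$, the right hand side takes the same value at $(za,w)$ and at $(z,wa^*)$ for $a\in Q$. So the range of $\Theta$ commutes with $R(Q)$.

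It follows that the Stinespring space $\mathcal K$, obtained from the algebraic tensor product $Q\odot L^2(N)q$ and the form
\[
\la h\otimes z,h'\otimes w\ra=\la\Theta(h'^*h)z,w\ra,
\]
is a normal $Q$-bimodule for $a(h\otimes z)b=ah\otimes zb$. For $\zeta=q\otimes y$ we have $V(\Phi)=m(\la g\zeta g^*,\zeta\ra)$. By \eqref{eq-ergodic}, this is the squared norm of the central part of $\zeta$, and so it does not depend on $m$.

The map $h\otimes z\mapsto h\Phi(S)z$ from $\mathcal K$ to $qL^2(N)q$ is bimodular. It is contractive, since convexity of the norm gives
\[
\Big\Vert\sum_lh_l\Phi(S)z_l\Big\Vert_2^2\leq n\Big(\Big\Vert\sum_lh_lS(z_lg)\Big\Vert_2^2\Big)=\Big\Vert\sum_lh_l\otimes z_l\Big\Vert^2 .
\]
It sends the central part of $\zeta$ to $\Pi\Phi(S)y$, which proves the inequality.

(2) For $g\in\U(Q)$, use \eqref{eq-affine} with $u=x_j^*gx_i$, $z=yg^*$ and $w=y$, and sum over $i$ and $j$. Since $\Phi(T_i)(yg^*)=(\Phi(T_i)y)g^*$, we get
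\[
\la\Phi(S^*gS)(yg^*),y\ra=c(g)+F(g)+\overline{F(g^*)},
\]
where $c$ is a bounded function that does not depend on $\Phi$, and
\[
F(g)=\sum_{i,j}\big\la\Phi(T_i)y,\ T_j^*(x_j^*gx_i)^*\,yg\big\ra .
\]
Put $C(m)=m(c(g))$. Invariance of $m$ under inversion yields
\[
V(\Phi)=C(m)+2\re\, m(F(g)).
\]

To compute $m(F(g))$, we define vectors in $L^2(N)$ by
\[
r_g=\sum_jT_j^*(x_j^*g),\qquad \beta=m(r_g^*\,yg).
\]
Note that $\la\eta,\kappa^*yg\ra=\la\kappa,yg\eta^*\ra$ for $\eta,\kappa\in L^2(N)$. So Lemma \ref{lem-commute} allows us to replace $T_j^*(x_j^*gx_i)$ by $T_j^*(x_j^*g)x_i$ in $m(F(g))$, and
\[
m(F(g))=\sum_i\la\Phi(T_i)y,x_i^*\beta\ra=\la\Phi(S)y,\beta\ra .
\]
It remains to show that $\beta=\Pi\Phi_m(S)y$.

Let $h$ belong to the generating group $\mathcal G$ under which $m$ is invariant. Right invariance of $m$ and Lemma \ref{lem-commute}, applied in the same way, give
\[
\beta=m(r_{gh}^*\,ygh)=m(h^*r_g^*\,ygh)=h^*\beta h .
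\]
Thus $\beta\in qL^2(N)q$ and $\beta$ is $Q$-central. Next let $e\in\fn\cap Q'\cap qNq$. A third application of Lemma \ref{lem-commute}, together with $ge=eg$, gives
\begin{align*}
\la\beta,e\ra=m(\la yg,r_ge\ra)&=\sum_jm\big(\la yg,T_j^*(x_j^*ge)\ra\big)\\
&=\sum_jm\big(\la T_j(yg),x_j^*eg\ra\big)=\la\Phi_m(S)y,e\ra .
\end{align*}
Such elements $e$ are dense in the range of $\Pi$, so $\beta=\Pi\Phi_m(S)y$.
\end{proof}

\begin{theorem}\label{thm-unique}
\begin{enumerate}
\item Let $Q$ be admissible and let $T$ be a dual operator. Then $\Phi_m(T)$ is the same for all means $m$ for $Q$. We denote it by $\Phi_Q(T)$.
\item Let $Q\subseteq N$ be a unital subalgebra satisfying \eqref{eq-F}, and let $m$ be a mean for $Q$. Let $S=\sum_{i=1}^rx_iT_i$, where $x_i\in N$ and the $T_i$ are $m$-null dual operators, and suppose that $S$ commutes with $R(Q)$. If $n$ is a mean for a unital subalgebra and every $\Phi_n(T_i)$ commutes with $R(Q)$, then $\Phi_n(S)=S$.
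\end{enumerate}
\end{theorem}

\begin{proof}
We first observe that a vector $\eta\in L^2(N)q$ vanishes if $\Pi(x\eta)=0$ for all $x\in\fn$. Indeed, $\eta$ is then orthogonal to all $x^*p$ with $p\in Q'\cap qNq$ a projection of finite trace, and these vectors are total in $L^2(N)q$.

(1) Let $m_1,m_2$ be means for $Q$. Fix $x\in\fn$ and $y\in\fn q$, and put $S=xT$ and $d_i=\Pi\Phi_{m_i}(S)y$. Proposition \ref{prop-ball} gives four equations,
\[
V(\Phi_{m_i})=C(m_j)+2\re\la d_i,d_j\ra,\qquad i,j\in\{1,2\}.
\]
Add the two equations with $i=j$ and subtract the other two. The terms $V$ and $C$ cancel, leaving $2\norm{d_1-d_2}_2^2=0$. By the observation, $\Phi_{m_1}(T)y=\Phi_{m_2}(T)y$. Both operators vanish on $L^2(N)(1-q)$, so they are equal.

(2) Fix $x,y\in\fn$, and apply Proposition \ref{prop-ball} to $xS$. Put $d=\Pi xSy$ and $d'=\Pi x\Phi_n(S)y$. The map $\Phi_m$ fixes every operator that commutes with $R(Q)$. Hence $\Phi_m(xS)=xS$ and, by \eqref{eq-ergodic},
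\[
V(\Phi_m)=m\big(\la g(xSy)g^*,xSy\ra\big)=\norm{d}_2^2.
\]
So \eqref{eq-ball} gives $C(m)=-\norm{d}_2^2$. For $\Phi_n$ we then obtain
\[
\norm{d'}_2^2\leq V(\Phi_n)=-\norm{d}_2^2+2\re\la d',d\ra,
\]
which forces $d'=d$. By the observation, $\Phi_n(S)y=Sy$.
\end{proof}

\begin{corollary}\label{cor-rules}
Let $Q\subseteq qNq$ be admissible and let $T$ be a dual operator.
\begin{enumerate}
\item For $v\in\U(N)$ we have $\Phi_{vQv^*}(T)=R_v^*\Phi_Q(T)R_v$. In particular, $\Phi_Q(T)$ commutes with $R_v$ whenever $vQv^*=Q$.
\item For a non-zero projection $p\in Q'\cap qNq$ we have $\Phi_{Qp}(T)=\Phi_Q(T)R_p$.
\item Let $B$ be admissible with $Q\subseteq B\subseteq qNq$. If $\Phi_Q(T)$ commutes with $R(B)$, then $\Phi_B(T)=\Phi_Q(T)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $m$ be a mean for $Q$.

(1) The image of $m$ under $g\mapsto vgv^*$ is a mean for $vQv^*$. By Theorem \ref{thm-unique}(1) and \eqref{eq-drop},
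\[
\la\Phi_{vQv^*}(T)z,w\ra=m(\la T(zvgv^*),wvgv^*\ra)=\la\Phi_Q(T)(zv),wv\ra .
\]

(2) The image of $m$ under $g\mapsto gp$ is a mean for $Qp$, and it gives $\Phi_{Qp}(T)=R_p\Phi_Q(T)R_p$. Now apply (1) with $v=1-2p$.

(3) Let $n$ be a mean for $B$. For $F\in\ell^\infty(\U(B))$ put
\[
\widetilde n(F)=\tfrac12\,n_h\Big(n_{h'}\Big(m_g\big(F(hgh')+F(h'^*g^*h^*)\big)\Big)\Big),
\]
where the subscripts indicate the variables. This state is invariant under inversion and under the translations that preserve $n$, so it is a mean for $B$. Take $F(u)=\la T(zu),wu\ra$. For fixed $h,h'\in\U(B)$, \eqref{eq-drop} and the hypothesis give
\[
m_g(F(hgh'))=\la\Phi_Q(T)(zh),wh\ra=\la\Phi_Q(T)z,w\ra.
\]
The second term has the same mean, since $m$ is invariant under inversion. Thus $\Phi_B(T)=\Phi_{\widetilde n}(T)=\Phi_Q(T)$.
\end{proof}

\section{Dual operators from conjugate variables}\label{sec:dual}

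We return to a generating space $\X\subseteq M$ and to the inclusion $D\subseteq N$ of Section \ref{sec:core}. The operator $L_\xi$ below is a free difference quotient followed by $\varphi\otimes{\rm id}$. It need not be bounded, but the failure is carried by an operator affiliated with $M$. The commutation relation responsible for this is a non-tracial form of an identity of Dabrowski \cite{Da10}.

\begin{lemma}\label{lem-bounded}
For each conjugate variable $\xi$ there is a linear operator $L_\xi$ on $\Pol(\X)\Omega$ such that
\begin{equation}\label{eq-L}
L_\xi\Omega=0,\qquad[L_\xi,\rho(a)]=f_\xi(a)p_\Omega\quad(a\in\X).
\end{equation}
Given conjugate variables $\xi_1,\dots,\xi_r$ and $y_1,\dots,y_r\in\Pol(\X)$, there is an injective positive element $k\in M$ such that all operators $ky_iL_{\xi_i}$ are bounded.
\end{lemma}

\begin{proof}
Write $f=f_\xi$. On the tensor algebra of $\X$, define $H$-valued linear maps $L$ and $\ell$ by $L(1)=0$, $\ell(1)=\xi$ and, for $a\in\X$,
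\begin{align*}
L(ya)&=\rho(a)L(y)+f(a)\varphi(y)\Omega,\\
\ell(za)&=\rho(a)\ell(z)-\overline{f(a^\flat)}\,\varphi(z)\Omega .
\end{align*}
We claim that
\begin{equation}\label{eq-Ll}
\la L(y),z\Omega\ra=\la y\Omega,\ell(z)\ra
\end{equation}
for all $y$ and $z$. For $z=1$ this is the definition of a conjugate variable. If it holds for $z$ and all $y$, then \eqref{eq-rho} gives
\begin{align*}
\la L(y),za\Omega\ra&=\la L(ya^\flat),z\Omega\ra-f(a^\flat)\varphi(y)\overline{\varphi(z)}\\
&=\la y\Omega,\rho(a)\ell(z)\ra-f(a^\flat)\varphi(y)\overline{\varphi(z)}=\la y\Omega,\ell(za)\ra .
\end{align*}
So the claim follows by induction. By \eqref{eq-Ll}, $L(y)$ depends only on $y\Omega$ and $\ell(z)$ depends only on $z\Omega$. We obtain closable operators $L_\xi$ and $\ell_\xi$ on $\Pol(\X)\Omega$, each contained in the adjoint of the other, and \eqref{eq-L} holds. Since $L_\xi\Omega=0$, the range of $\ell_\xi$ is orthogonal to $\Omega$.

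The column $\eta\mapsto(\ell_{\xi_i}y_i^*\eta)_{i=1}^r$ from $\Pol(\X)\Omega$ to $H^r$ has a densely defined adjoint. Let $G$ be its closure, and let $a\in\X$. The commutator of the column with $\rho(a)$ is bounded, with range in $(\C\Omega)^r$. Hence $\rho(a)$ preserves the domain of $G$, and $G\rho(a)\eta-\rho(a)^{\oplus r}G\eta\in(\C\Omega)^r$ on that domain. The range of $G$ is orthogonal to $(\C\Omega)^r$. So for $\eta\in{\rm dom}(G^*G)$ and $\eta'\in{\rm dom}(G)$ we have
\[
\la G\rho(a)\eta,G\eta'\ra=\la\rho(a)^{\oplus r}G\eta,G\eta'\ra=\la G\eta,G\rho(a^\flat)\eta'\ra=\la\rho(a)G^*G\eta,\eta'\ra .
\]
Thus $\rho(a)G^*G\subseteq G^*G\rho(a)$. It follows that $k=(1+G^*G)^{-1/2}$ belongs to $\rho(\X)'=M$. Finally, $Gk$ is a contraction, and the adjoint of its $i$-th component extends $ky_iL_{\xi_i}$.
\end{proof}

We use the same symbol for a bounded operator $xL_\xi$ and its extension to $H$. Let us note that $M$ is automatically non-abelian if $\xi\neq0$ and $\dim(\X+\C1)\geq3$. Indeed, choose $c,b\in\X$ with $f_\xi(c)=1$, $f_\xi(b)=0$ and $b\notin\C1$. If $bc=cb$, then \eqref{eq-L} gives $p_\Omega\rho(b)=\rho(b)p_\Omega$, so that $b$ is a scalar, a contradiction.

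For $\xi\in H$, define $\Lambda_\xi:L^2(N)\to L^2(D)$ by $\Lambda_\xi(\eta\otimes d)=\la\eta,\xi\ra d$.

\begin{lemma}\label{lem-core}
Let $\xi$ be a conjugate variable, and let $x\in M$ be such that $K=xL_\xi$ is bounded. Then
\begin{equation}\label{eq-core}
[K\otimes1,R_a]z=x\Lambda_\xi(E(z)a),\qquad a\in\X,\ z\in L^2(N),
\end{equation}
and $K^*\otimes1$ is a dual operator.
\end{lemma}

\begin{proof}
By density we may take $z=yp\lambda(h)$, where $y\in\Pol(\X)$, $p\in P$, and $h\in L^1(\R)$ is such that $\lambda(h)=\int h(t)\lambda_t\,dt$ lies in $\fn$. For a projection $d\in D$ of finite trace,
\[
zad=\int_\R h(t)\,y\sigma_t(a)\Omega\otimes p\lambda_td\ dt.
\]
Write $L_\xi y\Omega=y'\Omega$ with $y'\in\Pol(\X)$. By \eqref{eq-L},
\[
Ky\sigma_t(a)\Omega=xy'\sigma_t(a)\Omega+\varphi(y)f_\xi(\sigma_t(a))x\Omega.
\]
Integrating, we get $(K\otimes1)(zad)=((K\otimes1)z)ad+x\Lambda_\xi(E(z)ad)$, and letting $d$ increase to $1$ proves \eqref{eq-core}. In particular $[K\otimes1,R_a]$ vanishes on $L^2(D)^\perp$, so its adjoint has range in $L^2(D)$. Since $K^*\otimes1$ commutes with $R(D)$, it is a dual operator.
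\end{proof}

We now construct an operator to which Theorem \ref{thm-unique}(2) applies. Atoms are ruled out below by differentiating an eigenvalue equation, a method used in \cite{CS16,MSW17} and, for eigenoperators, in \cite{Ne17}.

\begin{proposition}\label{prop-test}
Suppose that $M$ is not abelian and that $\X$ has a non-zero conjugate variable. Then $M$ is a factor which is not of type {\rm I}. Moreover, after enlarging $\X$ if necessary, there are an operator $S\in B(H)\setminus M$, a unital abelian subalgebra $Q_0\subseteq N$ satisfying \eqref{eq-F}, and a mean $m$ for $Q_0$, such that
\begin{enumerate}
\item $S\otimes1$ is a finite sum $\sum_ix_iT_i$, with $x_i\in M$ and $m$-null dual operators $T_i$;
\item $S\otimes1$ commutes with $R(Q_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the space of conjugate variables. We distinguish three cases according to the spectrum of $\Delta$ on $\mathcal C$. In the second and third, $Q_0$ will be a diffuse abelian subalgebra of $M$ with expectation. It is then admissible by Lemma \ref{lem-adm}(2), so any mean $m$ for $Q_0$ makes all dual operators $m$-null. We repeatedly use that $xp_\Omega y\neq0$ for non-zero $x,y\in M$. We also use that every $b\in M_\varphi$ satisfies $\rho(b)p_\Omega=bp_\Omega$, $p_\Omega\rho(b)=p_\Omega b$ and $R_b=\rho(b)\otimes1$.

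\vspace{4pt}

{\it Case 1: $\mathcal C$ contains no eigenvector of $\Delta$.} Choose $\xi\in\mathcal C$ and $c\in\X$ with $f_\xi(c)=1$. By Lemma \ref{lem-bounded} there is an injective $k\in M$ such that $S^*=kL_\xi$ is bounded. Then $S\otimes1$ is a dual operator and
\begin{equation}\label{eq-c1}
[S^*,\rho(c)]=kp_\Omega .
\end{equation}
Let $Q_0=\{\lambda_t:t\in\R\}''\subseteq D$. Then \eqref{eq-F} and (2) hold. Let $m$ be the image under $t\mapsto\lambda_t$ of a symmetric invariant mean on the discrete group $\R$. By \eqref{eq-core}, property (1) follows once we show that
\[
m\big(\norm{\Lambda_\xi(E(x\lambda_ty)a)}_2\big)=0,\qquad a\in\X,\ x\in\fn,\ y\in N.
\]
Approximate $x$ in $\norm{\cdot}_2$ by sums of elements $bp\lambda(h)$ with $b\in M$, $p\in P$ and $\lambda(h)\in\fn$. Then approximate $\lambda(h)y$ in $\norm{\cdot}_2$ by sums of elements $b'd$ with $b'\in M$ and $d\in D\cap\fn$. This replaces $x\lambda_ty$, uniformly in $t$, by sums of elements $bp\lambda_tb'd$. For these we have
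\[
\Lambda_\xi\big(E(bp\lambda_tb'd)a\big)=\varphi(b\sigma_t(b'))\,p\lambda_t\,\Lambda_{\Delta^{-it}\xi}(da).
\]
Write $da=\sum_l\eta_l\otimes e_l$ with $(e_l)$ an orthonormal basis of $L^2(D)$. Then
\[
\norm{\Lambda_{\Delta^{-it}\xi}(da)}_2^2=\sum_l|\la\Delta^{it}\eta_l,\xi\ra|^2,
\]
and the series converges uniformly in $t$. The spectral measure of $\xi$ has no atoms, so each term is the Fourier transform of a finite measure with no atom at $0$. Its Ces\`aro averages over translates tend to $0$ uniformly, so its mean is $0$. This proves (1).

\vspace{4pt}

In the remaining cases $\mathcal C$ contains a vector $\xi\neq0$ with $\Delta\xi=\mu\xi$. Then $f_\xi\circ\sigma_t=\mu^{it}f_\xi$. Take $x\in\X$ with $f_\xi(x)=1$, and let $c$ be a $\sigma$-weak limit point of the Ces\`aro averages of $\mu^{-it}\sigma_t(x)$. Then $\sigma_t(c)=\mu^{it}c$ and $f_\xi(c)=1$. Being entire, $c$ belongs to $\X$.

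\vspace{4pt}

{\it Case 2: $\mu\neq1$.} Comparing eigenvalues gives $f_\xi(c^*)=0$. By \eqref{eq-adjoint}, the conjugate variable $\xi'$ satisfies $f_{\xi'}(c^*)=1$ and $f_{\xi'}(c)=0$.

Let $s,s'\in M_\varphi$ be the projections onto the kernels of $c$ and $c^*$. Then $\rho(s)\rho(c)=0=\rho(c)\rho(s')$. If $k$ is injective and $kL_\xi$ is bounded, it follows that
\[
0=\rho(s)[kL_\xi,\rho(c)]\rho(s')=ksp_\Omega s'.
\]
So $s=0$ or $s'=0$. Exchanging $(c,\xi,\mu)$ and $(c^*,\xi',\mu^{-1})$ if necessary, we may assume that $c$ is injective.

Choose $k$ as in Lemma \ref{lem-bounded} such that $kL_\xi$, $kcL_\xi$ and $kL_{\xi'}$ are bounded. Put $Y=c^*c\in M_\varphi$, so that $\rho(Y)=\rho(c)\rho(c^*)$. By \eqref{eq-rho} we have $p_\Omega\rho(c^*)=\mu p_\Omega c^*$. If $e$ is the projection onto an eigenspace of $Y$, then
\[
0=\rho(e)[kL_\xi,\rho(Y)]\rho(e)=\mu\,kep_\Omega ec^*,
\]
and $e=0$ because $k$ and $c$ are injective. Thus $Q_0=W^*(Y)\subseteq M_\varphi$ is diffuse. Define
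\[
S^*=kcL_\xi-\mu\,(kL_{\xi'})c^* .
\]
Property (1) follows from Lemma \ref{lem-core}. We have
\begin{equation}\label{eq-c2}
[S^*,\rho(c)]=kcp_\Omega,\qquad[S^*,\rho(c^*)]=-\mu kp_\Omega c^*,
\end{equation}
and hence
\[
[S^*,\rho(Y)]=kcp_\Omega\rho(c^*)-\mu\rho(c)kp_\Omega c^*=\mu kcp_\Omega c^*-\mu kcp_\Omega c^*=0.
\]
This gives (2).

\vspace{4pt}

{\it Case 3: $\mu=1$.} By \eqref{eq-adjoint}, $J\xi\in\mathcal C$. Passing to $\xi+J\xi$ or $i(\xi-J\xi)$ before choosing $c$, we may assume that $f_\xi$ is self-adjoint, and then that $c=c^*$. Let $B$ be the von Neumann algebra generated by $\X_0=\X\cap\ker f_\xi$. It is globally $\sigma$-invariant, and $B\neq\C1$ since $M$ is not abelian. By \eqref{eq-conj}, $f_\xi$ vanishes on $\Pol(\X_0)$, and \eqref{eq-conj} remains true when each $x_j$ is either $c$ or a monomial in $\X_0$. So $\xi$ is a conjugate variable for $\C c+B$, with $f_\xi|_B=0$. We enlarge $\X$ to the set of entire elements of $\C c+B$.

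Suppose first that $B\cap M_\varphi=\C1$. Then $B$ is a factor and is not of type I, so it has a diffuse abelian subalgebra $Q_0$ with expectation. Take $S^*=kL_\xi$ bounded, with $k$ injective. Then (1) and \eqref{eq-c1} hold. For $a\in B$, the space $L^2(D)a$ is contained in $\overline{B\Omega}\otimes L^2(D)$, on which $\Lambda_\xi$ vanishes. By \eqref{eq-core}, $S\otimes1$ commutes with $R(B)$, which gives (2).

Otherwise there is a projection $r\in B\cap M_\varphi$ different from $0$ and $1$. Put $r_1=r$, $r_2=1-r$ and $Y=r_1cr_1+r_2cr_2\in M_\varphi$. Choose $k$ as in Lemma \ref{lem-bounded} such that $kL_\xi$ and $kr_2L_\xi$ are bounded. Both operators commute with $\rho(r)$. An eigenprojection of $Y$ commutes with $r$. If $e$ is its product with $r_1$ or $r_2$, then
\[
0=\rho(e)[kL_\xi,\rho(Y)]\rho(e)=kep_\Omega e,
\]
so $e=0$. Thus $Q_0=W^*(Y)\subseteq M_\varphi$ is diffuse. Define $S^*=(kr_2L_\xi)r_1$. Then (1) holds, and
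\begin{equation}\label{eq-c3}
[S^*,\rho(c)]=kr_2p_\Omega r_1 .
\end{equation}
Hence $[S^*,\rho(Y)]=\sum_{j=1}^2kr_2r_jp_\Omega r_jr_1=0$, which gives (2).

\vspace{4pt}

{\it Conclusion.} By \eqref{eq-c1}, \eqref{eq-c2} and \eqref{eq-c3}, in every case
\[
[S^*,\rho(c)]=kxp_\Omega y,\qquad (x,y)\in\{(1,1),\,(c,1),\,(1-r,r)\}.
\]
This operator has rank one, so $S\notin M$.

Let $e$ be a central projection of $M$. It is central in $N$. By \eqref{eq-drop} with $v=1-2e$, each $\Phi_m(T_i)$ commutes with $R_e=e\otimes1$. Therefore so does $S\otimes1=\Phi_m(S\otimes1)$, and $e$ commutes with $kxp_\Omega y$. After replacing $e$ by $1-e$ if necessary, it annihilates both $kx\Omega$ and $y\Omega$. Then $ex=ey=0$, and so $e=0$. Thus $M$ is a factor.

On a type I factor, every faithful normal state has a diagonalizable modular operator and every subalgebra with expectation is atomic. The first property fails in Case 1 and the second fails in Cases 2 and 3. So $M$ is not of type I.
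\end{proof}

From now on $\X$ is enlarged as in Proposition \ref{prop-test}.

\begin{corollary}\label{cor-obstruction}
Under the hypotheses of Proposition \ref{prop-test}, for every unital admissible subalgebra $Q\subseteq N$ there is a dual operator $T$ such that $\Phi_Q(T)$ does not commute with $R(N)$.
\end{corollary}

\begin{proof}
Suppose not, and take $S\otimes1=\sum_ix_iT_i$ and $Q_0$ from Proposition \ref{prop-test}. Each $\Phi_Q(T_i)$ commutes in particular with $R(Q_0)$. Theorem \ref{thm-unique}(2) gives
\[
S\otimes1=\sum_ix_i\Phi_Q(T_i)\in R(N)'=N.
\]
By \eqref{eq-fixed} we get $S\in M$, a contradiction.
\end{proof}

\section{Applications}\label{sec:app}

Throughout this section, {\it $M$ is a non-abelian von Neumann algebra with a faithful normal state and a generating space that has a non-zero conjugate variable}. By Proposition \ref{prop-test}, $M$ is a factor and is not of type I. The results apply in particular to all non-abelian algebras in Example \ref{ex-conj}.

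\subsection{Cartan subalgebras and regular amenable subalgebras}

\begin{theorem}\label{thm-cartan}
Let $P$ be any von Neumann algebra. Every finite amenable regular subalgebra $Q\subseteq M\vt P$ with expectation satisfies $Q\preceq P$. Consequently $M\vt P$ has no Cartan subalgebra, and in particular $M$ has none.
\end{theorem}

\begin{proof}
Suppose that $Q\npreceq P$. By Lemma \ref{lem-adm}(2), $Q$ is admissible in $N$. Choose $\psi$ with $Q\subseteq\M_\psi$. The normalizer of $Q$ in $N$ contains $\Nor_\M(Q)$ and $\U(L_\psi)$, so it generates $N$. By Corollary \ref{cor-rules}(1), $\Phi_Q(T)$ commutes with $R(N)$ for every dual operator $T$. This contradicts Corollary \ref{cor-obstruction}.

If $A\subseteq\M$ were a Cartan subalgebra, we would have $A\preceq P$, and (I3) would give $M\vt\mathcal Z(P)\preceq A$. By (I1), $M\vt\mathcal Z(P)$ would contain a non-zero abelian projection. This is impossible, since $M$ is a factor which is not of type I.
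\end{proof}

For subalgebras of $M$ itself, the finiteness assumption can be removed. We use that every amenable factor has a Cartan subalgebra, which follows from the classification in \cite{Co76,Kr76,Ha87}. We also use that in a type ${\rm II}_1$ von Neumann algebra every projection is equivalent to a projection in any given maximal abelian subalgebra \cite[Section 3]{Ka84}.

\begin{theorem}\label{thm-regular}
The factor $M$ has no diffuse amenable regular subalgebra with expectation.
\end{theorem}

\begin{proof}
Take $P=\C$, and suppose that $Q$ is such a subalgebra, with expectation $E_Q$. Its center is regular and with expectation. The sum of the atoms of $\mathcal Z(Q)$ is central in $M$, so $\mathcal Z(Q)$ is either atomic or diffuse. Theorem \ref{thm-cartan} excludes the second possibility. Thus $Q$ is a direct sum of amenable factors, none of type I. It therefore has a Cartan subalgebra $A_1$, which is diffuse.

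Fix $v\in\Nor_M(Q)$ and a dual operator $T$. Then $A_2=vA_1v^*$ is also a Cartan subalgebra of $Q$, and both $A_i$ are admissible. We claim that
\[
Z=\Phi_{A_1}(T)-\Phi_{A_2}(T)
\]
is zero. Choose faithful normal states $\psi_i=\psi_i\circ E_Q$ with $A_i\subseteq M_{\psi_i}$. Their Connes cocycle lies in $Q$, so
\[
\widetilde Q=Q\vee L_{\psi_1}=Q\vee L_{\psi_2}.
\]
This algebra is the continuous core of $Q$, so it is amenable and of type II. It is generated by unitaries normalizing $A_i$, for either $i$. Hence $\Phi_{A_1}(T)$, $\Phi_{A_2}(T)$ and $Z$ commute with $R(\widetilde Q)$.

Assume that $Z\neq0$, and let $e\in\mathcal Z(\widetilde Q)$ be the smallest central projection with $Z=ZR_e$. If $ZR_q=0$ for a projection $q\in\widetilde Q$, then the same holds for the central support of $q$. Therefore
\begin{equation}\label{eq-support}
ZR_q\neq0\quad\text{for every non-zero projection }q\in\widetilde Qe.
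\end{equation}

Let $C_i$ be a maximal abelian subalgebra of $\widetilde Q$ containing $A_i\vee L_{\psi_i}$. The trace is semifinite on $C_i$. Choose projections of finite trace $p_1\in C_1e$ and $p_2\in C_2$ with $p_2\widetilde Qp_1\neq0$. They have equivalent non-zero subprojections. By \cite{Ka84}, applied in $p_i\widetilde Qp_i$, we may take these subprojections $q_i$ in $C_ip_i$. Since they are finite, there is $u\in\U(\widetilde Q)$ with $uq_2u^*=q_1$. Put $q=q_1$ and $A_3=uA_2u^*$. Then $q$ commutes with $A_1$ and $A_3$, and $\Phi_{A_3}(T)=\Phi_{A_2}(T)$ by Corollary \ref{cor-rules}(1).

The algebra $B=q\widetilde Qq$ is amenable, its unit has finite trace, and it contains the admissible algebras $A_1q$ and $A_3q$. So $B$ is admissible. For $i\in\{1,3\}$, Corollary \ref{cor-rules}(2) shows that $\Phi_{A_iq}(T)=\Phi_{A_i}(T)R_q$, and this operator commutes with $R(B)$. Corollary \ref{cor-rules}(3) now gives
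\[
\Phi_{A_1}(T)R_q=\Phi_B(T)=\Phi_{A_3}(T)R_q .
\]
Thus $ZR_q=0$, contradicting \eqref{eq-support}. The claim is proved.

By the claim and Corollary \ref{cor-rules}(1), $\Phi_{A_1}(T)$ commutes with $R_v$ for every $v\in\Nor_M(Q)$, hence with $R(M)$. It also commutes with $R(L_{\psi_1})$, and so with $R(N)$. Since $T$ was arbitrary, this contradicts Corollary \ref{cor-obstruction}.
\end{proof}

\subsection{Tensor product decompositions}

\begin{theorem}\label{thm-prime}
The factor $M$ is prime: if $M=M_1\vt M_2$, then $M_1$ or $M_2$ is of type {\rm I}.
\end{theorem}

\begin{proof}
Take $P=\C$, and suppose that neither factor is of type I. Choose diffuse abelian subalgebras $A_i\subseteq M_i$ with expectation, and put $A=A_1\vt A_2$. By Lemma \ref{lem-adm}(2), the algebras $A_1$, $A_2$ and $A$ are admissible. Let $T$ be a dual operator. By Corollary \ref{cor-rules}(1), $\Phi_{A_1}(T)$ commutes with $R(A_1\vt M_2)$, and $\Phi_{A_2}(T)$ commutes with $R(M_1\vt A_2)$. Both commute with $R(A)$, so Corollary \ref{cor-rules}(3) gives
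\[
\Phi_{A_1}(T)=\Phi_A(T)=\Phi_{A_2}(T).
\]
Hence $\Phi_A(T)$ commutes with $R(M)$. It also commutes with $R(L_\psi)$ for any $\psi$ with $A\subseteq M_\psi$, and therefore with $R(N)$. This contradicts Corollary \ref{cor-obstruction}.
\end{proof}

\end{document}
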